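\documentclass[11pt]{amsart}
\usepackage[a4paper,text={155mm,230mm},centering]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\Bl{B\ell}
\def\rhot{\rho^{(2)}}
\def\sm{\smallsetminus}

\begin{document}

\title[Failure of primary decomposition]{Iterated satellites and the failure of primary decomposition in the knot concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological knot concordance group has no primary decomposition along Alexander polynomials. The same holds for every term of the solvable filtration and for every graded quotient $\cF_n/\cF_{n.5}$ with $n\ge1$: in each case, both decomposition maps have cokernel of infinite rank. This settles the primary decomposition problem for these groups in the negative. We also show that knots of bounded unknotting number, or of bounded bridge number, do not generate the topological concordance group. The proofs use iterated satellites and alternating sums of $L^2$-signatures.
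\end{abstract}

\maketitle

\section{Introduction}

A finitely generated torsion module over a principal ideal domain splits into primary parts, and these split into cyclic modules. Levine's classification of high dimensional knots up to concordance follows this plan~\cite{Lev69}. Over $\Q$, his algebraic concordance group is a direct sum indexed by the irreducible factors of Alexander polynomials, and each summand is generated by forms on cyclic modules.

For knots in $S^3$, the algebraic invariants are only the first layer. Let $\cC$ be the group of oriented knots in $S^3$ modulo locally flat concordance. Cochran, Orr and Teichner~\cite{COT03} introduced the \emph{solvable filtration}
\[
\cdots\subset\cF_{n.5}\subset\cF_n\subset\cdots\subset\cF_1\subset\cF_{0.5}\subset\cF_0\subset\cC .
\]
Levine's invariants vanish on $\cF_{0.5}$, and the Casson--Gordon obstructions vanish on $\cF_{1.5}$. Each quotient $\cF_n/\cF_{n.5}$ has infinite rank~\cite{CHL09}.

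Many results suggest that the Alexander polynomial organizes these deeper layers too. Splitting theorems for knots with coprime Alexander polynomials were proved for Casson--Gordon invariants by S.-G.~Kim~\cite{Kim05}, for metabelian $\rhot$-invariants by S.-G.~Kim and T.~Kim~\cite{KK08}, and for higher order $\rhot$-invariants by M.~H.~Kim, S.-G.~Kim and T.~Kim~\cite{KKK19}. Cochran, Harvey and Leidy found large subgroups of $\cF_n/\cF_{n.5}$ which decompose along polynomials~\cite{CHL11}.

\subsubsection*{The primary decomposition problem}

We use the formulation of Cha~\cite[Appendix~A]{Cha21}. Let $\Lambda=\Q[t^{\pm1}]$, and write $\lambda^*(t)=\lambda(t^{-1})$. Let $\cG$ be a subgroup of $\cC$ or a graded quotient of the solvable filtration. For an irreducible $\lambda\in\Lambda$, define subgroups
\begin{align*}
\cG_\lambda&=\{[K]\in\cG \mid \Delta_K \text{ is a product of powers of $\lambda$ and $\lambda^*$, up to a unit}\},\\
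\cG^\lambda&=\{[K]\in\cG \mid \Delta_K \text{ is coprime to $\lambda$}\}.
\end{align*}
The inclusions and projections give homomorphisms
\[
\Phi_L\colon\bigoplus_\lambda\cG_\lambda\longrightarrow\cG,
\qquad
\Phi_R\colon\cG\longrightarrow\bigoplus_\lambda\cG/\cG^\lambda,
\]
where $\lambda$ is taken up to units and up to $\lambda\leftrightarrow\lambda^*$. The group $\cG$ is \emph{left primary decomposable} if $\Phi_L$ is an isomorphism, and \emph{right primary decomposable} if $\Phi_R$ is an isomorphism.

\begin{question}[see \cite{Cha21,KKK19}]\label{question}
Is the topological concordance group left or right primary decomposable? What about the terms and the graded quotients $\cF_n/\cF_{n.5}$ of its solvable filtration?
\end{question}

Our first result answers all of these in the negative.

\begin{theoremalpha}\label{thm:primary}
Let $n\ge1$. Let $\cG$ be either $\cF_n/\cF_{n.5}$ or any subgroup of $\cC$ containing $\cF_n$. Then the cokernels of $\Phi_L$ and $\Phi_R$ have infinite rank. In particular, $\cG$ is neither left nor right primary decomposable.
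\end{theoremalpha}

We compare this with two earlier results. Stoltzfus showed that over $\Z$ the primary parts of the algebraic concordance group interact at primes dividing resultants~\cite{Sto77}. That phenomenon concerns Seifert forms, so it gives no information on $\cF_{0.5}$. Livingston found a knot whose Alexander polynomial has a coprime factorization that is not realized by any splitting up to \emph{smooth} concordance~\cite{Liv19}. His knot is topologically slice, so it vanishes in $\cC$, and he prescribes the prime factors allowed in the summands. Theorem~\ref{thm:primary} allows summands that are primary for arbitrary polynomials, and it holds at every depth.

\begin{remark}
We disprove surjectivity only. We do not decide whether $\Phi_L$ and $\Phi_R$ are injective. In particular, the conjecture that concordant knots with coprime Alexander polynomials are slice~\cite{KKK19} is not settled here.
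\end{remark}

\subsubsection*{Generation by knots of bounded complexity}

Decomposition into cyclic pieces fails as well. Let $M(K)$ be the zero surgery on $K$, and let $A(K)=H_1(M(K);\Lambda)$ be the rational Alexander module. Let $\cN_u\subset\cC$ be the subgroup generated by all knots $K$ such that $A(K)$ can be generated by $u$ elements. These subgroups form an increasing filtration with union~$\cC$.

\begin{theoremalpha}\label{thm:cyclic}
For all $u\ge0$ and $n\ge1$, the image of $\cN_{u+1}\cap\cF_n$ in $\cC/(\cN_u+\cF_{n.5})$ has infinite rank.
\end{theoremalpha}

The group $\cN_u$ contains every knot of unknotting number at most $u$~\cite{Nak81}. It also contains every knot whose group has $u+1$ generators. So $\cC$ is not generated by knots of bounded unknotting number, bridge number or tunnel number. In the smooth category, the statement on unknotting numbers follows from the homomorphisms of Dai, Hom, Stoffregen and Truong~\cite{DHST21}, which are not defined on~$\cC$.

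\subsubsection*{Knots which do not split}

Both theorems come from the following result. It says that every Seifert form is realized by a knot whose Alexander module cannot be broken up by concordance, however many summands are used.

\begin{theoremalpha}\label{thm:main}
Let $n\ge1$, and let $R$ be a knot with nontrivial Alexander polynomial. Then there is a knot $K$ with the following properties.
\begin{enumerate}
\item $K$ and $R$ have a common Seifert matrix, and $K\#{-R}\in\cF_n$.
\item If $m\ne0$ and $L_1,\dots,L_s$ are knots such that $mK\#L_1\#\cdots\#L_s\in\cF_{n.5}$, then $A(R)$ is isomorphic to a submodule of $A(L_i)$ for some $i$.
\end{enumerate}
\end{theoremalpha}

In particular, whenever a nonzero multiple of $K$ is concordant to a connected sum, the Alexander polynomial of a single summand is divisible by $\Delta_K$.

The proof builds on the method of Cha and Kim for iterated satellite operators~\cite{CK24}, which develops ideas of~\cite{CHL09}. They use the Blanchfield self-pairing of the axis to show that the innermost companion survives in a solvable quotient, and they absorb the contribution of the patterns, slice or not, into a Cheeger--Gromov bound. We also use many axes at once, as in~\cite{CT07,CK08}. The new difficulty is that the knots $L_i$ are chosen after $K$, so that neither their number nor their $\rhot$-invariants can be bounded. We explain how to cancel their contribution at the beginning of Section~\ref{sec:main}.

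\subsubsection*{Organization of the paper}
Section~\ref{sec:deduction} deduces Theorems~\ref{thm:primary} and~\ref{thm:cyclic} from Theorem~\ref{thm:main}. Section~\ref{sec:prelim} collects the facts we need on $L^2$-signatures, Blanchfield forms and satellite cobordisms. Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

Manifolds are compact and oriented. We use the same symbol for a knot and its concordance class, and for a homomorphism and its restrictions to subspaces.

\section{Graded quotients and Alexander modules}\label{sec:deduction}

In this section we assume Theorem~\ref{thm:main} and fix $n\ge1$.

\begin{lemma}\label{lem:independent}
Let $\{R_k\}$ be an infinite family of slice knots such that $A(R_k)$ does not embed in $A(R_j)$ for $j\ne k$. Let $K_k$ be the knot that Theorem~\ref{thm:main} associates with $R_k$. Suppose that $H\subset\cC$ is generated by knots $L$ such that no $A(R_k)$ embeds in $A(L)$. Then the knots $K_k$ lie in $\cF_n$ and are linearly independent in $\cC/(H+\cF_{n.5})$.
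\end{lemma}

\begin{proof}
By Theorem~\ref{thm:main}(1), $K_k\in\cF_n$ and $A(K_k)\cong A(R_k)$. A relation in which $K_k$ has coefficient $m\neq0$ can be written as $mK_k\#L_1\#\cdots\#L_s\in\cF_{n.5}$. Here each $L_i$ is, up to sign, one of the given generators of $H$ or a knot $K_j$ with $j\ne k$. Since $A(-L)\cong A(L)$, the module $A(R_k)$ embeds in no $A(L_i)$. This contradicts Theorem~\ref{thm:main}(2).
\end{proof}

For $k\ge1$, let $Q_k$ be the pretzel knot $P(2k+1,-2k-1,2k+1)$. It is a ribbon knot with Alexander polynomial $\lambda_k\lambda_k^*$, where $\lambda_k=(k+1)t-k$. The polynomials $\lambda_1,\lambda_1^*,\lambda_2,\lambda_2^*,\dots$ are pairwise coprime. In particular, $A(Q_k)\cong\Lambda/(\lambda_k\lambda_k^*)$ is cyclic.

\begin{proof}[Proof of Theorem~\ref{thm:primary}]
Apply Lemma~\ref{lem:independent} with $R_k=Q_1\#Q_2\#Q_k$ for $k\ge3$ and $H=\cC^{\lambda_1}+\cC^{\lambda_2}$. It shows that the natural map $\cG\to\cC/(H+\cF_{n.5})$ has image of infinite rank. This map factors through
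\[
\overline\cG=\cG/(\cG^{\lambda_1}+\cG^{\lambda_2}),
\]
so $\overline\cG$ has infinite rank.

Every $\cG_\lambda$ is contained in $\cG^{\lambda_1}$ or in $\cG^{\lambda_2}$. Hence the cokernel of $\Phi_L$ surjects onto $\overline\cG$. The formula $(x_\lambda)\mapsto x_{\lambda_1}-x_{\lambda_2}$ defines a surjection $\bigoplus_\lambda\cG/\cG^\lambda\to\overline\cG$ which vanishes on the image of $\Phi_R$. Hence the cokernel of $\Phi_R$ surjects onto $\overline\cG$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Let $R_k$ be the connected sum of $u+1$ copies of $Q_k$. The minimal number of generators of $A(R_k)$ is $u+1$. Since $\Lambda$ is a PID, $A(R_k)$ does not embed in a module generated by $u$ elements. So Lemma~\ref{lem:independent} applies with $H=\cN_u$. The resulting knots $K_k$ lie in $\cN_{u+1}$, because $A(K_k)\cong A(R_k)$.
\end{proof}

\section{Preliminaries on $L^2$-signatures and satellite cobordisms}\label{sec:prelim}

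Denote the derived series of a group $G$ by $G^{(k)}$. The rational derived series is given by $G_r^{(0)}=G$ and $G_r^{(k+1)}=\ker\{G_r^{(k)}\to H_1(G_r^{(k)};\Q)\}$. The quotient $G/G_r^{(k)}$ is poly-torsion-free-abelian (PTFA), and its $k$th derived subgroup is trivial. PTFA groups are torsion-free, and their subgroups and finite products are PTFA.

If $\Gamma$ is PTFA, then $\Q\Gamma$ is an Ore domain~\cite[Proposition~2.5]{COT03}. We write $\cK$ for its skew field of fractions. By \cite[Propositions~2.9 and~2.11]{COT03} and duality,
\begin{equation}\label{eq:acyclic}
H_*(M(K);\cK)=0\quad\text{for every nontrivial homomorphism }\pi_1M(K)\to\Gamma.
\end{equation}

For a closed 3-manifold $M$ and $\phi\colon\pi_1M\to G$, let $\rhot(M,\phi)\in\mathbb{R}$ be the Cheeger--Gromov invariant. For a 4-manifold over $G$, the sum of the $\rhot$-invariants of the boundary components equals the $L^2$-signature minus the ordinary signature. The following properties are in \cite[Section~5]{COT03}, \cite[Section~2]{COT04} and \cite{CG85}.

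\begin{lemma}\label{lem:rho}
\leavevmode
\begin{enumerate}
\item $\rhot(M,\phi)$ depends only on $M$ and the kernel of $\phi$. It is zero if $\phi$ is trivial.
\item If $\phi\colon\pi_1M(K)\to G$ has infinite cyclic image, then $\rhot(M(K),\phi)$ equals the average $\rho_0(K)$ of the Levine--Tristram signature of $K$ over the unit circle.
\item For each $M$ there is a constant $c>0$ such that $|\rhot(M,\phi)|\le c$ for all $\phi$.
\end{enumerate}
\end{lemma}

A knot $K$ lies in $\cF_{n.5}$ if $M(K)$ bounds a 4-manifold called an \emph{$n.5$-solution}. We need only the following properties. The first is part of the definition, and the others are \cite[Proposition~4.3 and Theorem~4.2]{COT03}.

\begin{theorem}[\cite{COT03}]\label{thm:COT}
Let $V$ be an $n.5$-solution with $\partial V=M(K)$, and let $\phi\colon\pi_1V\to\Gamma$ be a homomorphism to a PTFA group which is nontrivial on $\pi_1M(K)$.
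\begin{enumerate}
\item The inclusion induces $H_1(M(K))\cong H_1(V)$, and $b_2(V)=2h$ is even. There are classes $\ell_1,\dots,\ell_h,\ell'_1,\dots,\ell'_h$ in $H_2(V;\Z[\pi_1V/(\pi_1V)^{(n)}])$ with equivariant intersections $\ell_i\cdot\ell_j=0$ and $\ell_i\cdot\ell'_j=\delta_{ij}$.
\item $\dim_\cK H_2(V;\cK)\le 2h$.
\item If $\Gamma^{(n+1)}=\{e\}$, then $\rhot(M(K),\phi)=0$.
\end{enumerate}
\end{theorem}

Next, let $M$ be a closed 3-manifold over a PTFA group $\Gamma$ with $H_*(M;\cK)=0$. Its Blanchfield form~\cite[Theorem~2.13]{COT03}
\[
\Bl_\Gamma\colon H_1(M;\Q\Gamma)\times H_1(M;\Q\Gamma)\longrightarrow\cK/\Q\Gamma
\]
is given by $\Bl_\Gamma(x,y)=\xi\cdot y$, where $\xi$ is a 2-chain with coefficients in $\cK$ bounded by $x$. For disconnected $M$ it is the orthogonal sum of the forms of the components. For the abelianization of $\pi_1M(K)$ it is the classical nonsingular form $\Bl\colon A(K)\times A(K)\to\Q(t)/\Lambda$.

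Suppose that $\pi_1M(K)\to\Gamma$ has abelian image and sends a meridian to $g\ne e$. Then $\Q\Gamma$ is a free $\Lambda$-module via $t\mapsto g$, and
\begin{equation}\label{eq:induced}
H_1(M(K);\Q\Gamma)=\Q\Gamma\otimes_\Lambda A(K),\qquad
\Bl_\Gamma(a\otimes x,b\otimes y)=a\,f(g)\,\bar b,
\end{equation}
where $f\in\Q(t)$ represents $\Bl(x,y)$; see \cite[Theorem~4.7]{Lei06}.

Finally, we recall the cobordism associated with a satellite construction~\cite[Section~2]{CHL09}. Let $\gamma=(\gamma_1,\dots,\gamma_q)$ be an unlink in $S^3$ disjoint from a knot $R$. Replace a tubular neighborhood of each $\gamma_l$ with the exterior of a knot $J_l$, exchanging meridians and longitudes. This turns $R$ into a knot $R'=R(\gamma;J_1,\dots,J_q)$ in $S^3$. Connected sum is the case in which the $\gamma_l$ are meridians of $R$. For a pattern $P$ with axis $\eta$ we have $P(J)=P(U)(\eta;J)$, where $U$ is the unknot.

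Glue each $M(J_l)\times[0,1]$ to $M(R)\times[0,1]$ by identifying the surgery solid torus in $M(J_l)\times0$ with a tubular neighborhood of $\gamma_l\times0$. The result is the \emph{satellite cobordism} $E$, with
\[
\partial E=\partial_+E\sqcup-M(R'),\qquad \partial_+E=M(R)\sqcup M(J_1)\sqcup\dots\sqcup M(J_q).
\]
Up to homotopy, $E$ is obtained from $\partial_+E$ by identifying each $\gamma_l$ with a meridian of $J_l$. So $\pi_1E$ is normally generated by a meridian of $R$, which is freely homotopic to a meridian of $R'$, and $H_1(M(R))\cong H_1(E)\cong H_1(M(R'))$.

\begin{lemma}[{cf.\ \cite[Lemma~2.4]{CHL09}}]\label{lem:stack}
Let $X$ be obtained from $M(K)\times[0,1]$ by successively attaching satellite cobordisms, each along its lower end $M(R')$, to upper boundary components. Write $\partial X=\partial_+X\sqcup-M(K)$. Then $H_1(M(K))\cong H_1(X)$. For every homomorphism $\phi$ from $\pi_1X$ to a PTFA group, the map $H_2(\partial_+X;\cK)\to H_2(X;\cK)$ is surjective, and
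\[
\rhot(M(K),\phi)=\sum_{M}\rhot(M,\phi),
\]
where $M$ runs over the components of $\partial_+X$.
\end{lemma}

\begin{proof}
The statement on $H_1$ follows from the preceding paragraph. Consider one satellite cobordism $E\subset X$. If $\phi(\gamma_l)\ne e$, then $H_1(\gamma_l;\cK)=0$. Otherwise $\phi$ is trivial on $\pi_1M(J_l)$, and $H_1(\gamma_l;\cK)\to H_1(M(J_l);\cK)$ is an isomorphism. By Mayer--Vietoris, $H_2(\partial_+E;\cK)\to H_2(E;\cK)$ is surjective.

Also, $H_1(M(R');\cK)\to H_1(E;\cK)$ is injective. Indeed, either its domain vanishes by~\eqref{eq:acyclic}, or $\phi$ is trivial on $\pi_1E$ and the map is an isomorphism. Surjectivity for $X$ now follows from Mayer--Vietoris, by induction on the number of cobordisms.

Thus the intersection form of $X$ over $\cK$ vanishes. Taking the trivial group, so does the form over $\Q$. The $L^2$-signature is determined by the form over $\cK$~\cite[Section~5]{COT03}. Hence both signatures of $X$ are zero, which gives the formula.
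\end{proof}

\section{Iterated satellites which do not split}\label{sec:main}

This section is devoted to Theorem~\ref{thm:main}. A relation $mK\#L_1\#\cdots\#L_s\in\cF_{n.5}$ gives a linear relation among $\rhot$-invariants for each suitable coefficient system. A single such relation is of no use, since the terms coming from the $L_i$ are unknown. We therefore combine eight of them.

We divide the $L_i$ into three classes, and for each class we construct a homomorphism that is abelian on all of its members. We then take an alternating sum over all products of these three homomorphisms. Every $L_i$ cancels exactly, while a companion of $K$ contributes if its meridian survives under all three. The hypothesis on Alexander modules is used to find a division for which many companions do so.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $A=A(R)$, $d=\dim_\Q A>0$ and $q=3d$. Choose a $\Q$-basis $e_1,\dots,e_d$ of $A$ consisting of integral classes, and put
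\[
x_l=e_1+le_2+\dots+l^{d-1}e_d\qquad(1\le l\le q).
\]
Any $d$ of the $x_l$ form a basis, by the Vandermonde determinant. So
\begin{equation}\label{eq:generic}
\text{a proper submodule of $A$ contains $x_l$ for at most $d-1$ values of $l$.}
\end{equation}
Represent each $x_l$ by a curve $\gamma_l\subset S^3\sm R$ having linking number zero with $R$. After crossing changes among these curves, we may assume that $\gamma=(\gamma_1,\dots,\gamma_q)$ is an unlink in~$S^3$.

Fix a winding number zero pattern $P$ with axis $\eta$ such that $P(U)$ is slice and $\Bl(\eta,\eta)\ne0$. For example, take $P(U)=Q_1$ and let $\eta$ be an unknotted curve generating the cyclic module $A(Q_1)$; then $\Bl(\eta,\eta)\neq0$ by nonsingularity. Let $c$ be a bound as in Lemma~\ref{lem:rho}(3) for both $M(R)$ and $M(P(U))$. Choose a knot $T$ with Arf invariant zero such that
\begin{equation}\label{eq:T}
\rho_0(T)>20\,cqn .
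\end{equation}
A sum of a large even number of trefoils of the appropriate handedness will do. Define
\[
K=R\bigl(\gamma;P^{n-1}(T),\dots,P^{n-1}(T)\bigr).
\]

Since the linking numbers vanish, $R$ has a Seifert surface disjoint from $\gamma$. Its image is a Seifert surface for $K$ with the same Seifert matrix. The knot $K\#{-R}$ is obtained from the Arf invariant zero knot $T$ by $n$ successive satellite constructions, each performed on a slice knot along curves of linking number zero. Such a knot lies in $\cF_n$, by \cite[Proposition~3.1]{COT04} and \cite[Section~7]{CHL09}. This proves~(1).

To prove (2), suppose that
\[
K^+=mK\#L_1\#\cdots\#L_s\in\cF_{n.5},
\]
where $m\neq0$ and $A$ embeds in none of the $A(L_i)$. Changing all signs if necessary, assume $m>0$. We build a 4-manifold from the following pieces.
\begin{enumerate}
\item An $n.5$-solution $V$ bounded by $M(K^+)$.
\item The satellite cobordism for the connected sum. Its upper boundary consists of the $M(L_i)$ and $m$ copies of $M(K)$.
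\item On each copy of $M(K)$, the satellite cobordism whose upper boundary consists of $M(R)$ and $q$ copies of $M(P^{n-1}(T))$.
\item On each copy of $M(P^{j}(T))$, for $j=n-1,\dots,1$ in turn, the satellite cobordism with upper boundary $M(P(U))\sqcup M(P^{j-1}(T))$.
\end{enumerate}
Let $X$ be the union of the pieces in (2)--(4), and let $W=V\cup_{M(K^+)}X$. Then
\[
\partial W=\bigsqcup_{i=1}^sM(L_i)\ \sqcup\ \bigsqcup_{a=1}^m\Bigl(M_a\sqcup\bigsqcup_{l=1}^q\bigsqcup_{k=1}^nM^k_{a,l}\Bigr).
\]
Here $M_a$ is a copy of $M(R)$, the manifold $M^k_{a,l}$ is a copy of $M(P(U))$ for $k<n$, and $M^n_{a,l}$ is a copy of $M(T)$.

Let $\pi=\pi_1W$, and join each boundary component to the base point by a path. Let $\epsilon\colon\pi\to H_1(W)=\Z$ be the abelianization. It sends the meridians in $M(K^+)$, $M(L_i)$ and $M_a$ to $1$. Let $\mu^k_{a,l}$ be the meridian in $M^k_{a,l}$. By construction, $\mu^1_{a,l}$ is conjugate in $\pi$ to $\gamma_l\subset M_a$, and $\mu^{k+1}_{a,l}$ is conjugate to $\eta\subset M^k_{a,l}$. The curves $\gamma_l$ and $\eta$ are null-homologous in these 3-manifolds, and $\mu^k_{a,l}$ normally generates $\pi_1M^k_{a,l}$. It follows by induction on $k$ that
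\begin{equation}\label{eq:depth}
\text{the image of $\pi_1M^k_{a,l}$ lies in $\pi^{(k)}$.}
\end{equation}

We will use the homomorphisms given by the next proposition, whose proof is in Section~\ref{sec:homs}.

\begin{proposition}\label{prop:homs}
There are homomorphisms $\phi_\nu\colon\pi\to G_\nu$, $\nu=1,2,3$, satisfying the following.
\begin{itemize}
\item[(H1)] Each $G_\nu$ is PTFA and $G_\nu^{(n+1)}=\{e\}$.
\item[(H2)] For each $i$, some $\phi_\nu$ has abelian image on $\pi_1M(L_i)$.
\item[(H3)] There are at least $2m/5$ pairs $(a,l)$ such that $\phi_\nu(\mu^n_{a,l})\ne e$ for all three values of $\nu$.
\end{itemize}
\end{proposition}

For a subset $I\subset\{1,2,3\}$, possibly empty, let
\[
\phi_I=\bigl(\epsilon,(\phi_\nu)_{\nu\in I}\bigr)\colon\pi\longrightarrow\Z\times\prod_{\nu\in I}G_\nu .
\]
For a component $M$ of $\partial W$, define
\[
\delta(M)=\sum_{I\subset\{1,2,3\}}(-1)^{|I|}\rhot(M,\phi_I).
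\]
By (H1), Lemma~\ref{lem:stack} and Theorem~\ref{thm:COT}(3), we have $\sum_M\rhot(M,\phi_I)=\rhot(M(K^+),\phi_I)=0$ for each $I$. Therefore
\begin{equation}\label{eq:zero}
\sum_M\delta(M)=0 .
\end{equation}
We evaluate the terms of this sum.

First let $M=M(L_i)$, and choose $\nu$ as in (H2). On $\pi_1M$ the kernel of $\epsilon$ is the commutator subgroup, which lies in the kernel of $\phi_\nu$. So for $\nu\notin I$, the maps $\phi_I$ and $\phi_{I\cup\{\nu\}}$ have the same kernel on $\pi_1M$. By Lemma~\ref{lem:rho}(1) the eight terms cancel in pairs, and $\delta(M(L_i))=0$.

Next let $M=M^n_{a,l}$, and put $I_0=\{\nu\mid\phi_\nu(\mu^n_{a,l})\ne e\}$. By \eqref{eq:depth} and (H1), the group $\phi_I(\pi_1M)$ is torsion-free abelian, and hence generated by the image of the meridian. Also $\epsilon$ vanishes on $\pi_1M$, since $n\ge1$. So $\rhot(M,\phi_I)$ equals $\rho_0(T)$ if $I\cap I_0\ne\emptyset$, and is zero otherwise. It follows that
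\[
\delta(M^n_{a,l})=-\rho_0(T)\sum_{I\cap I_0=\emptyset}(-1)^{|I|}=
\begin{cases}-\rho_0(T)&\text{if }I_0=\{1,2,3\},\\0&\text{otherwise.}\end{cases}
\]

There remain $m(1+q(n-1))\le mqn$ components. Each is a copy of $M(R)$ or $M(P(U))$, and so satisfies $|\delta(M)|\le8c$. By (H3) and \eqref{eq:T},
\[
\sum_M\delta(M)\le-\frac{2m}{5}\rho_0(T)+8cmqn<0 .
\]
This contradicts \eqref{eq:zero}. So Theorem~\ref{thm:main} follows from Proposition~\ref{prop:homs}.\qed

\subsection{Proof of Proposition~\ref{prop:homs}}\label{sec:homs}

We use the following consequence of duality, which is proved in Section~\ref{sec:isotropy}.

\begin{lemma}\label{lem:isotropy}
Let $\psi\colon\pi\to\Gamma$ be nontrivial on $\pi_1M(K^+)$, where $\Gamma$ is PTFA and $\Gamma^{(n)}=\{e\}$. Let $Y$ be a union of components of $\partial W$, on each of which $\psi$ is nontrivial. Then $\Bl_\Gamma(x,y)=0$ for all $x,y$ in the kernel of $H_1(Y;\Q\Gamma)\to H_1(W;\Q\Gamma)$.
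\end{lemma}

For $S\subset\{1,\dots,s\}$, let $B_S=\bigoplus_{i\in S}A(L_i)$. For $1\le a\le m$, identify $H_1(M_a;\Lambda)$ with $A$, and define a submodule
\[
Z_a(S)=\{x\in A\mid (x,y)\in A\oplus B_S\text{ maps to zero in $H_1(W;\Lambda)$ for some }y\}.
\]
We say that $S$ \emph{absorbs} $a$ if $Z_a(S)=A$. The next lemma is the only place where we use the assumption on the modules $A(L_i)$.

\begin{lemma}\label{lem:intersect}
If $S$ and $S'$ both absorb $a$, then $|S\cap S'|\ge2$. The case $S=S'$ is included.
\end{lemma}

\begin{proof}
Let $D$ be the kernel of $A\oplus B_S\to H_1(W;\Lambda)$. Let $p_1\colon D\to A$ and $p_2\colon D\to B_{S\cap S'}$ be the projections. Since $S$ absorbs $a$, the map $p_1$ is surjective.

Suppose that $(x,y)\in\ker p_2$. Given $x'\in A$, choose $y'\in B_{S'}$ such that $(x',y')$ maps to zero in $H_1(W;\Lambda)$. The elements $y$ and $y'$ are supported on disjoint sets of boundary components, so they pair trivially. Lemma~\ref{lem:isotropy} with $\psi=\epsilon$ gives $\Bl(x,x')=0$. As $x'$ is arbitrary and $\Bl$ is nonsingular, $x=0$.

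Thus $\ker p_2\subset\ker p_1$, and $A$ is a quotient of $p_2(D)\subset B_{S\cap S'}$. Over a PID, every quotient of a finitely generated torsion module is isomorphic to a submodule of it. So $A$ embeds in $B_{S\cap S'}$. Since $A$ is nonzero and embeds in no $A(L_i)$, we have $|S\cap S'|\ge2$.
\end{proof}

Lemma~\ref{lem:intersect} forces absorbing sets to be rare, by the following known estimate. The sharp constant is $1/9$~\cite{AK98,FT99}. A weaker one suffices for us, and we include a short proof by the spectral method of Friedgut~\cite{Fri08}.

\begin{lemma}\label{lem:coloring}
Let $\mathcal{S}$ be a family of subsets of $\{1,\dots,s\}$ such that $|S\cap S'|\ge2$ for all $S,S'\in\mathcal{S}$. For a uniformly random map $\chi\colon\{1,\dots,s\}\to\{1,2,3\}$, the probability $p$ that $\chi^{-1}(1)\in\mathcal{S}$ is at most $1/5$.
\end{lemma}

\begin{proof}
Let $f$ be the indicator function of this event on $\{1,2,3\}^s$. We use the inner product given by the uniform probability measure. Let $N_\theta$ be the operator on functions on $\{1,2,3\}$ that fixes constants and multiplies functions of mean zero by $\theta$. Its matrix has diagonal entries $(1+2\theta)/3$ and off-diagonal entries $(1-\theta)/3$. Put $F(\theta)=\langle f,N_\theta^{\otimes s}f\rangle$.

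Any two points in the support of $f$ agree in at least two coordinates. So the polynomial $F$ is divisible by $(1+2\theta)^2$. On the other hand, expanding $f$ in an orthonormal product eigenbasis gives
\[
F(\theta)=\sum_{k\ge0}w_k\theta^k,\qquad w_k\ge0,\qquad w_0=p^2,\qquad\sum_kw_k=p.
\]
Both $F$ and $F'$ vanish at $-1/2$, and hence so does $F-\theta F'=\sum_k(1-k)w_k\theta^k$. Since $(k-1)2^{-k}\le1/4$ for $k\ge2$, we obtain
\[
p^2=\sum_{k\ge2}(k-1)\bigl(-\tfrac12\bigr)^kw_k\le\tfrac14(p-p^2).
\]
So $p\le1/5$.
\end{proof}

We now define the coefficient systems. For $S\subset\{1,\dots,s\}$, let $N_S\subset\pi$ be the normal closure of the images of the commutator subgroups of $\pi_1M(L_i)$, $i\in S$. For $k\ge1$, let
\[
G_S^k=(\pi/N_S)\big/(\pi/N_S)_r^{(k)}.
\]
Since $N_S\subset\pi^{(1)}$, we have $G^1_S=\Z$, and $\epsilon$ factors through each $G_S^k$.

Put $\Gamma=G_S^k$ and $\Pi=\ker\{\pi\to\Gamma\}$, so that $H_1(W;\Q\Gamma)=H_1(\Pi;\Q)$. We will use the following observation.
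\begin{itemize}
\item[($*$)] If $z\in\Pi$ is trivial in $G_S^{k+1}$, then its class in $H_1(W;\Q\Gamma)$ lies in the image of $\bigoplus_{i\in S}H_1(M(L_i);\Q\Gamma)$.
\end{itemize}
Indeed, $z$ vanishes in $H_1(\Pi/N_S;\Q)$, so its class in $H_1(\Pi;\Q)$ is a linear combination of classes of elements of $N_S$. The group $N_S$ is generated by conjugates of loops in the $M(L_i)$, $i\in S$, that lie in $\Pi$. The class of such a conjugate is a $\Gamma$-translate of a class coming from $H_1(M(L_i);\Q\Gamma)$.

The next lemma is a version of the inductive argument in \cite[Section~4.2]{CK24}. In \cite[Section~6]{CK24}, an unwanted boundary component is capped off with an $n$-solution. We cannot do that, since the $L_i$ need not even be algebraically slice. Instead we separate their Blanchfield forms from that of the pattern by a Laurent series expansion.

\begin{lemma}\label{lem:survive}
If $x_l\notin Z_a(S)$, then $\mu^k_{a,l}$ is nontrivial in $G_S^{k+1}$ for $1\le k\le n$.
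\end{lemma}

\begin{proof}
The meridian $\mu^1_{a,l}$ is conjugate to $\gamma_l\subset M_a$, which represents $x_l$. So the case $k=1$ follows from ($*$) with $\Gamma=\Z$.

Suppose that the assertion holds for some $k$ with $1\le k\le n-1$. Let $\Gamma=G_S^{k+1}$, and let $\Gamma_0$ be the kernel of $\epsilon\colon\Gamma\to\Z$. Note that $\Gamma^{(n)}=\{e\}$. By \eqref{eq:depth}, $\pi_1M^k_{a,l}$ maps into the abelian subgroup $\Gamma^{(k)}\subset\Gamma_0$. By the induction hypothesis, its meridian maps to an element $g\ne e$ of $\Gamma_0$. For $i\in S$, the group $\pi_1M(L_i)$ also has abelian image in $\Gamma$, and its meridian maps to an element $t_i$ with $\epsilon(t_i)=1$. Thus \eqref{eq:induced} applies to all of these 3-manifolds.

Assume that $\mu^{k+1}_{a,l}$ is trivial in $G_S^{k+2}$. Then so is the axis $\eta\subset M^k_{a,l}$. By ($*$), there is $y\in\bigoplus_{i\in S}H_1(M(L_i);\Q\Gamma)$ such that $(1\otimes\eta,y)$ maps to zero in $H_1(W;\Q\Gamma)$. By Lemma~\ref{lem:isotropy}, this element pairs trivially with itself. Let $\beta\in\Q(t)$ represent $\Bl(\eta,\eta)$. Using \eqref{eq:induced}, we obtain an equation
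\begin{equation}\label{eq:beta}
\beta(g)=b_0+\sum_j b_j\,f_j(t_{i_j})\,b'_j\quad\text{in }\cK,
\end{equation}
where the sum is finite, $b_0,b_j,b_j'\in\Q\Gamma$, $f_j\in\Q(t)$ and $i_j\in S$.

Choose $\tau\in\Gamma$ with $\epsilon(\tau)=1$, and let $\cK_0$ be the skew field of fractions of $\Q\Gamma_0$. Conjugation by $\tau$ extends to $\cK_0$. Let $\cK_0((\tau))$ be the resulting skew field of Laurent series $\sum_{r\ge r_0}c_r\tau^r$ with $c_r\in\cK_0$. It contains $\Q\Gamma$, and hence $\cK$. The series with all $c_r\in\Q\Gamma_0$ form a subring $\Omega$ containing $\Q\Gamma$.

If $f\in\Q(t)$ has Laurent expansion $\sum_r\alpha_rt^r$ at zero, then $f(t_i)=\sum_r\alpha_rt_i^r$. This lies in $\Omega$, because $t_i^r\in\Gamma_0\tau^r$. So \eqref{eq:beta} shows that $\beta(g)\in\Omega$. But $g\in\Gamma_0$, so $\beta(g)$ lies in $\cK_0$ and equals its own constant term. Therefore $\beta(g)\in\Q\Gamma_0$.

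Write $\beta=\beta_1/\beta_2$ with $\beta_1,\beta_2\in\Lambda$. Then $\beta_2(g)\beta(g)=\beta_1(g)$ in $\Q\Gamma_0$. Comparing the terms supported on the infinite cyclic subgroup $\langle g\rangle$, we see that $\beta_2$ divides $\beta_1$ in $\Lambda$. This contradicts $\Bl(\eta,\eta)\ne0$, and completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:homs}]
Choose $\chi\colon\{1,\dots,s\}\to\{1,2,3\}$ uniformly at random, and let $S_\nu=\chi^{-1}(\nu)$. Fix $a$. By Lemmas~\ref{lem:intersect} and~\ref{lem:coloring}, each $S_\nu$ absorbs $a$ with probability at most $1/5$. So with probability at least $2/5$, none of $S_1,S_2,S_3$ absorbs $a$. By averaging, we can fix $\chi$ so that this holds for at least $2m/5$ values of~$a$.

Let $G_\nu=G_{S_\nu}^{n+1}$, and let $\phi_\nu\colon\pi\to G_\nu$ be the quotient map. Then (H1) holds by construction, and (H2) holds with $\nu=\chi(i)$.

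Suppose that no $S_\nu$ absorbs $a$. By \eqref{eq:generic}, the union of the three proper submodules $Z_a(S_\nu)$ contains $x_l$ for at most $3(d-1)<q$ values of $l$. So some $x_l$ lies in none of them. By Lemma~\ref{lem:survive}, $\phi_\nu(\mu^n_{a,l})\ne e$ for $\nu=1,2,3$. This proves~(H3).
\end{proof}

\subsection{Blanchfield forms on the boundary}\label{sec:isotropy}

It remains to prove Lemma~\ref{lem:isotropy}. It is the self-annihilation property of Blanchfield bordisms; compare \cite{CHL09}, \cite[Theorem~4.12]{Cha14} and \cite[Section~4.3]{CK24}. We give the argument because we apply it to several boundary components at once.

\begin{proof}[Proof of Lemma~\ref{lem:isotropy}]
Since $\Gamma^{(n)}=\{e\}$, the classes $\ell_i$ and $\ell_i'$ of Theorem~\ref{thm:COT}(1) define classes in $H_2(V;\Q\Gamma)$. Their intersection matrix has the form $\left(\begin{smallmatrix}0&I\\I&*\end{smallmatrix}\right)$, which is invertible over $\Q\Gamma$. By Theorem~\ref{thm:COT}(2), they form a basis of $H_2(V;\cK)$.

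By \eqref{eq:acyclic} for $M(K^+)$, we have $H_2(W;\cK)=H_2(V;\cK)\oplus H_2(X;\cK)$. By Lemma~\ref{lem:stack} the second summand comes from $\partial W$, so it pairs trivially with all of $H_2(W;\cK)$. Consequently, a class in $H_2(W;\cK)$ that is orthogonal to every $\ell_i$ and $\ell_i'$ is orthogonal to all of $H_2(W;\cK)$.

Let $x$ and $y$ lie in the kernel of $H_1(Y;\Q\Gamma)\to H_1(W;\Q\Gamma)$. Choose $u,v\in H_2(W,Y;\Q\Gamma)$ with $\partial u=x$ and $\partial v=y$. The intersections of $u$ with the $\ell_i$ and $\ell_i'$ lie in $\Q\Gamma$. Since the matrix above is invertible, we can make them all zero by adding to $u$ a $\Q\Gamma$-linear combination of the $\ell_i$ and $\ell_i'$. This does not change $\partial u$.

By \eqref{eq:acyclic}, $H_*(Y;\cK)=0$. So $u$ and $v$ determine classes $\hat u,\hat v\in H_2(W;\cK)$, and $\hat u\cdot\hat v=0$ by what we have just shown.

We compute this intersection in another way. Represent $u$ and $v$ by chains with coefficients in $\Q\Gamma$ that are products in a collar of $Y$. To represent $\hat u$, remove the part of $u$ in the collar, and close up the rest in the inner copy of $Y$ using a 2-chain $\xi$ with coefficients in $\cK$ and $\partial\xi=x$. Intersect this cycle with $v$. The part of $u$ outside the collar contributes an element of $\Q\Gamma$, and $\xi$ contributes $\pm\,\xi\cdot y$. Therefore
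\[
0=\hat u\cdot\hat v\equiv\pm\Bl_\Gamma(x,y)\mod\Q\Gamma. \qedhere
\]
\end{proof}

\end{document}
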